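\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{(S^2\times S^2)}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Kb}{\overline{K3}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Spin}{\operatorname{Spin}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Smooth structures on stabilised $4$-manifolds]
{Infinitely many smooth structures on stabilised $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use connected sums along a Riemann surface, and the product formula for
their extremal Seiberg-Witten invariants, to show that every closed oriented
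smooth $4$-manifold acquires infinitely many smooth structures after connected
sum with a suitable number of copies of $S^2\times S^2$. The fundamental group
is arbitrary and the new manifolds are minimal symplectic. For finite
fundamental groups we obtain bounds that depend only on the group.
\end{abstract}

\maketitle

\section{Statement of results}

A central open question in dimension four is whether every closed smooth
manifold has infinitely many smooth structures (see
\cite[Question 1]{Torres} for a recent statement). Gauge theory has given a
positive answer for a large range of simply connected manifolds. For other
fundamental groups the known results are mostly of two kinds. The first kind
produces \emph{some} exotic manifolds with a given group
\cite{Gompf}, \cite{Park}, \cite{BH}, but does not let one choose the
manifold. The second reaches prescribed homeomorphism types for special
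groups, where a topological classification is available. Thus Hambleton and
Kreck \cite{HK90} treat large algebraic surfaces with finite fundamental group,
and \cite{BSS}, \cite{LT} treat finite cyclic groups.

Here we answer the stable form of the question, in which the manifold is
arbitrary but one may add copies of $S^2\times S^2$. To our knowledge it was
not known that an arbitrary oriented manifold gains even a second smooth
structure in this way.

Our tool is the following operation. Let $X_1$ and $X_2$ contain surfaces of
genus $h$ and square zero. Remove tubular neighbourhoods and identify the two
boundaries $\Sigma\times S^1$ by an isomorphism of circle bundles. The result
$X_1\#_\Sigma X_2$ is the connected sum along $\Sigma$. Mu\~noz \cite{Munoz},
and Morgan, Szab\'o and Taubes \cite{MST}, found that for classes of degree
$2h-2$ on $\Sigma$ the Seiberg-Witten equations have a single solution on the
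neck, so that the invariants of the two sides multiply. One may therefore
put all the fundamental group on one side of the neck and all the variation of
the smooth structure on the other.

Manifolds are connected and oriented, and $\approx$ denotes an orientation
preserving homeomorphism. The main result is:

\begin{thm}\label{thm:1}
Let $M$ be a closed oriented topological $4$-manifold with vanishing
Kirby-Siebenmann invariant, for instance a smooth one. There is a number $k_0$
such that, whenever $k\ge k_0$ and $b^+(M)-b_1(M)+k$ is odd, the manifold
$M\#k\HH$ is homeomorphic to infinitely many pairwise non-diffeomorphic minimal
symplectic $4$-manifolds.
\end{thm}

Both hypotheses are necessary, the first for a smooth structure and the second
for an almost complex one. So these are the only stable obstructions to a
topological $4$-manifold being symplectic.

For finite groups no stabilisation has to appear in the statement.

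\begin{thm}\label{thm:2}
For each finite group $\pi$ there is a constant $C(\pi)$ with the following
property. Let $M$ be a closed oriented topological $4$-manifold with
fundamental group $\pi$ and vanishing Kirby-Siebenmann invariant. If $b^+$ is
odd, $\sigma\le 0$ and $2\chi+3\sigma\ge C(\pi)$, then $M$ is homeomorphic to
infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds.
\end{thm}

The last inequality is optimal up to the constant, since minimal symplectic
manifolds with $b^+>1$ have $2\chi+3\sigma\ge0$ \cite{TaubesGr}. If we do not
ask for symplectic forms, most even values of $b^+$ can be reached too.

\begin{cor}\label{cor:3}
Let $M$ be a closed oriented topological $4$-manifold with vanishing
Kirby-Siebenmann invariant.
\begin{enumerate}
\item If $b_1(M)=0$, then $M\#k\HH$ has infinitely many smooth structures for
all large $k$ such that $b^+(M)+k$ is not divisible by $8$.
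\item If $\pi_1(M)$ is finite and the universal cover is not spin, then $M$
has infinitely many smooth structures provided that $\min(b^+,b^-)$ is not
divisible by $8$ and exceeds a constant depending only on $\pi_1(M)$.
\end{enumerate}
\end{cor}

{\em Attributions:\/} We start from Baykur's decomposition of a $4$-manifold
into two Lefschetz fibrations \cite{Baykur}, and pass to an achiral fibration
as Etnyre and Fuller do \cite{EF}. Trading critical points for handles of the
base is the subtraction technique of \cite{EKKOS}. Killing loops by symplectic
sums is due to Gompf \cite{Gompf}, and the use of stable classification with
cancellation follows \cite{HK90}. Fine and Panov \cite{FP} proved that every
closed oriented manifold of even dimension is dominated by a symplectic one,
and we recall a degree one version in dimension four being credited to Gompf.
We claim no novelty for the existence of such a map. What we add is control of
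the full bordism class, and then of the homeomorphism type, with no condition
on the fundamental group.

\section{Seiberg-Witten invariants}

We collect the gauge theory that will be used. Let $X$ be a closed smooth
$4$-manifold with $b^+>1$. For a characteristic class $k\in H^2(X;\Z)$, let
$SW_X(k)$ be the sum of the invariants of the $\Spin^{\C}$ structures with
first Chern class $k$. Overall signs will play no role, and we identify
classes with their Poincar\'e duals.

\begin{defn}
A class $k$ is \emph{basic} if $SW_X(k)\ne0$. We write $\beta(X)$ for the
number of basic classes.
\end{defn}

This number is finite, and every basic class has $k^2\ge2\chi+3\sigma$
\cite{Witten}. A family on which $\beta$ is unbounded therefore contains
infinitely many diffeomorphism types. We need three standard facts.

\begin{enumerate}
\item[(a)] If $X$ is symplectic with canonical class $K_X$, then
$SW_X(K_X)=\pm1$ \cite{Taubes}.
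\item[(b)] A basic class vanishes on every embedded torus of square zero that
is not torsion in homology. This is the adjunction inequality
\cite[Theorem 2.4.8]{GS}.
\item[(c)] Let $Y$ be simply connected with $b^+>1$, and let $T\subset Y$ be
a torus of square zero with simply connected complement. Knot surgery on $T$
with a knot $J$ gives a manifold $Y_J\approx Y$. Under the natural
identification of homology groups,
$$\sum_k SW_{Y_J}(k)e^k=\pm\Delta_J(e^{2T})\sum_k SW_Y(k)e^k,$$
where $\Delta_J$ is the symmetrised Alexander polynomial. If $Y$ and $T$ are
symplectic and $J$ is fibred of genus $g$, then $Y_J$ is symplectic with
canonical class $K_Y+2gT$ \cite{FS}, \cite{FS6}.
\end{enumerate}

The product formula is the following. It is Theorem 2 of \cite{Munoz} when the
summands have $b_1=0$ and simple type, and Theorem 3.1 of \cite{MST} in
general.

\begin{prop}\label{prop:product}
Let $X=X_1\#_\Sigma X_2$, where $b^+(X_i)>1$ and $\Sigma$ has genus $h\ge2$
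and infinite order in the homology of each $X_i$. Let $X_i^\circ$ be the
exterior of $\Sigma$ in $X_i$. Let $k\in H^2(X;\Z)$ be a characteristic class
whose restriction to $\Sigma\times S^1$ is pulled back from a class of degree
$2h-2$ on $\Sigma$. Then
$$\sum_{k'}SW_X(k')=\pm\sum_{(\ell_1,\ell_2)}SW_{X_1}(\ell_1)\,SW_{X_2}(\ell_2).$$
Here $k'$ runs over the characteristic classes that have the same square as
$k$ and agree with $k$ on $X_1^\circ$ and on $X_2^\circ$. The $\ell_i$ are
characteristic classes of $X_i$ that agree with $k$ on $X_i^\circ$ and satisfy
$\ell_1^2+\ell_2^2=k^2-8(h-1)$.
\end{prop}

For Corollary~\ref{cor:3} only, we need the Bauer-Furuta invariant. Let
$\beta'(X)$ be the number of $\Spin^{\C}$ structures on which it does not
vanish. This is also finite when $b^+>1$ \cite{IL}. Neither $\beta$ nor
$\beta'$ decreases under blowing up \cite{GS}, \cite{Bauer}.

\begin{prop}[Bauer \cite{Bauer}]\label{prop:bauer}
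Let $X_1,\dots,X_n$ have $b_1=0$ and $b^+\equiv3\pmod4$. Give each of them a
$\Spin^{\C}$ structure with $c_1^2=2\chi+3\sigma$ and odd Seiberg-Witten
invariant. Suppose that $n=2$, or that $n=4$ and
$\sum b^+(X_i)\equiv4\pmod8$. Then the Bauer-Furuta invariant of
$X_1\#\cdots\#X_n$ with the sum of these structures is not zero.
\end{prop}

\section{Splitting and regluing}

In Sections 3 to 5 we fix a closed smooth $4$-manifold $M$, with stable normal
bundle $\nu$. We shall modify $M$ several times, and the following notion keeps
track of its stable diffeomorphism type.

\begin{defn}
An \emph{$M$-structure} on an oriented manifold $N$ is a map $f:N\to M$
together with a spin structure on $TN\oplus f^*\nu$. We write $[N]$ for the
bordism class of a closed $4$-manifold with an $M$-structure.
\end{defn}

The manifold $M$ has a tautological structure, with $f$ the identity. A spin
manifold has a structure with $f$ constant, and we put $\kappa=[K3]$.

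More generally, let $\Gamma\subset M$ be a connected complex with the homotopy
type of a graph, and choose a spin structure on $\nu|_\Gamma$. A spin manifold
with a map to $\Gamma$ then has an $M$-structure, and we say that this
structure \emph{comes from $\Gamma$}.

\begin{lem}\label{lem:graph}
If the structure of a closed $4$-manifold $D$ comes from such a $\Gamma$, then
$[D]=-\frac1{16}\sigma(D)\,\kappa$.
\end{lem}

\begin{proof}
As $\Omega_3^{\Spin}=0$, the inclusion of a point gives
$\Omega_4^{\Spin}(\Gamma)\cong\Omega_4^{\Spin}$. This group is infinite cyclic,
generated by $K3$.
\end{proof}

\begin{lem}\label{lem:reglue}
Let $N$ and $N'$ be closed $4$-manifolds with $M$-structures. Let a compact
$4$-manifold $U$ be embedded in $N$ preserving orientation and in $N'$
reversing it. Suppose that the two structures induced on $U$ agree up to
homotopy. Then the manifold obtained by removing both copies of $U$ and gluing
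the boundaries has an $M$-structure of class $[N]+[N']$. It is unchanged on
$N-U$.
\end{lem}

\begin{proof}
Deform the structure of $N'$ until the two agree on $U$. Attach $U\times[0,1]$
to the upper end of $(N\sqcup N')\times[0,1]$ along the two copies of $U$. The
structure extends over this bordism.
\end{proof}

\begin{rem}\label{rem:framing}
In a connected sum along $\Sigma$ the identification of the normal bundles can
be changed by any element of $H^1(\Sigma;\Z)$. Doing so changes the spin
structure induced on $\Sigma\times D^2$ by the mod $2$ reduction of that
element. Hence any two spin structures on the neighbourhoods of $\Sigma$ can be
made to match. If the manifolds and surfaces are symplectic, the sum is
symplectic for every identification, after scaling one of the forms
\cite{Gompf}.
\end{rem}

The next two statements are the classification results that we use.

\begin{prop}\label{prop:kreck}
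Suppose that $[X]=[M]$ and that $f:X\to M$ is an isomorphism on $\pi_1$. Then
$X\#r\HH$ is diffeomorphic to $M\#s\HH$, preserving orientation, for some $r$
and $s$.
\end{prop}

\begin{proof}
An $M$-structure is a lift of the stable normal bundle to
$\mathcal B=M\times B\Spin$, where $\mathcal B\to BSO$ classifies the sum of
$\nu$ and the universal bundle. Since $[X]=[M]$, the map $f$ has degree one.
A degree one map that is an isomorphism on $\pi_1$ is onto on $\pi_2$
\cite[Lemma 2.2]{Wall}. As $B\Spin$ is $3$-connected, the lifts of $X$ and of
$M$ to $\mathcal B$ are both $2$-connected.

Compose with the second Moore-Postnikov stage of $\mathcal B\to BSO$. We obtain
bordant normal $1$-smoothings of $X$ and $M$ in the same normal $1$-type.
The Euler characteristics have the same parity, because the signatures are
equal. Kreck's theorem \cite[Theorem C]{Kreck} says that such manifolds are
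stably diffeomorphic.
\end{proof}

\begin{prop}\label{prop:boyer}
Let $V$ and $V'$ be compact simply connected smooth spin $4$-manifolds with
boundary $\Sigma\times S^1$, inducing the same spin structure on it. Suppose
that they have the same $\chi$ and $\sigma$, and that $b^+(V)$ and $b^-(V)$ are
positive. Then the identity of the boundary extends to a homeomorphism
$V\approx V'$.
\end{prop}

\begin{proof}
Since $H_1(\partial V)$ is torsion free, $H_2(V)=H_2(\partial V)\oplus\Lambda$,
where the first summand is the radical and $\Lambda$ is even and unimodular.
Likewise $H_2(V')=H_2(\partial V)\oplus\Lambda'$. The lattices $\Lambda$ and
$\Lambda'$ are indefinite of the same rank and signature, so they are
isometric. The sum of an isometry with the identity of $H_2(\partial V)$ is
compatible with the exact sequences of the two pairs.

By Boyer \cite[Theorem 0.7 and Proposition 0.8]{Boyer}, for even forms and
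equal Kirby-Siebenmann invariants, such a compatible isometry is realised by a
homeomorphism extending the boundary map exactly when $V\cup-V'$ is spin. This
holds by hypothesis.
\end{proof}

\section{Lefschetz fibrations for $M$}

The aim of this section is to replace $M$ by a Lefschetz fibration over a
surface of high genus, without losing its bordism class.

Fix once and for all a genus $g_0\ge3$ and a surface bundle over a closed
surface, of non-zero signature, whose monodromy lies in the mapping class group
of the surface of genus $g_0$ with one boundary component. Such a bundle exists
for large $g_0$. Indeed the signature is non-zero on $H_2$ of the mapping class
group of a closed surface of genus at least three \cite{Meyer}, and in large
genus this $H_2$ does not change when a boundary component is added
\cite{Harer}.

By \cite[Theorem 5.1]{Baykur} we can write $M=W_+\cup-W_-$, where $W_+$ and
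$W_-$ are positive Lefschetz fibrations over the disc that induce the same open
book on their common boundary. The fibre $P$ has non-empty boundary and all
vanishing cycles are non-zero in $H_1(P)$. We call this a \emph{splitting} of
$M$. Fix vanishing paths on both sides, starting at the same page $P$. The
vanishing cycles of $W_-$ will be called the \emph{negative cycles}. By van
Kampen's theorem,
\begin{equation}\label{eq:pi1}
\pi_1(M)=\pi_1(P)/\langle\!\langle\text{vanishing cycles of $W_+$ and $W_-$}
\rangle\!\rangle.
\end{equation}

A splitting can be \emph{stabilised} along a properly embedded arc
$\alpha\subset P$. One attaches a band to $P$ at the ends of $\alpha$, and adds
the union of $\alpha$ and the core of the band as a new vanishing cycle on both
sides. This adds a cancelling pair of handles to each of $W_\pm$ and plumbs a
Hopf band to the open book, so it gives another splitting of $M$.

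A \emph{chain} is a sequence of simple closed curves in which consecutive
curves meet once transversely and all other pairs are disjoint.

\begin{lem}\label{lem:splitting}
There is a splitting of $M$ with at least one negative cycle and with the
following properties.
\begin{enumerate}
\item The curve $\partial P$ is connected. It is null-homotopic in a complex
$\Gamma_0$, formed by $P$ and some thimbles of $W_-$, which has the homotopy
type of a graph.
\item Each negative cycle $c$ belongs to a chain $c_1,\dots,c_{2g_0+1}$ of
negative cycles. The union $\Gamma_c$ of $\Gamma_0$ with the thimbles of this
chain has the homotopy type of a graph.
\end{enumerate}
\end{lem}

\begin{proof}
Take any splitting and stabilise it once. Call its page $P_0$ and its negative
cycles $b_1,\dots,b_m$. Choose disjoint arcs that cut $P_0$ into a disc, and
stabilise along all of them. This creates cycles $e_1,\dots,e_r$.

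Now treat the curves $b_1,\dots,b_m,e_1,\dots,e_r$ in turn. If $c_1$ is one of
them, it is homologically non-trivial in the current page, so some properly
embedded arc crosses it exactly once. Stabilise along this arc. Then stabilise
$2g_0-1$ more times, each time along the cocore of the band just attached. The
$2g_0$ new cycles form a chain together with $c_1$. At the end every negative
cycle belongs to one of these chains.

Let $P$ be the final page. Let $\Gamma_0$ be the union of $P$ with the thimbles
in $W_-$ of all the cycles created after $P_0$. Cancelling these thimbles
against their bands, in reverse order, shows that $\Gamma_0\simeq P_0$. For a
chain that starts at some $e_i$ we have $\Gamma_c=\Gamma_0$. For a chain that
starts at $b_i$ we have $\Gamma_c\simeq P_0\cup_{b_i}D^2$. This is again a
graph up to homotopy, because $b_i$ crosses some arc of $P_0$ exactly once.

It remains to follow the boundary. Attaching a band at the ends of $\alpha$
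reconnects the boundary arcs in the same way as cutting along $\alpha$ does.
Moreover each side of the band is homotopic across the new thimble to a
parallel copy of $\alpha$. So the new boundary corresponds, component by
component and up to homotopy in $\Gamma_0$, to the boundary of the old page cut
along $\alpha$.

After the stabilisations that create the $e_i$, the boundary is therefore
connected and homotopic to the boundary of a disc. The later stabilisations
come in pairs, the second along the cocore of the first band. Cutting along
that cocore restores the previous page. So each pair preserves the
connectedness of the boundary and its homotopy class in $\Gamma_0$.
\end{proof}

Fix such a splitting. Outside a neighbourhood $\partial P\times B^3$ of the
binding, the two fibrations join to give an achiral Lefschetz fibration over
$S^2$. On the boundary $\partial P\times S^2$ it is the projection to $S^2$.
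Replace $\partial P\times B^3$ by $D^2\times S^2$. We obtain an achiral
Lefschetz fibration $N_0\to S^2$ with closed fibre $F=P\cup D^2$, and with a
section whose neighbourhood is $D^2\times S^2$. The negative critical points
correspond to the negative cycles.

\begin{lem}\label{lem:N0}
The manifold $N_0$ has an $M$-structure with $[N_0]=[M]$. Its map $f$ is
constant on the section, sends $F$ into $\Gamma_0$, and is homotopic to the
inclusion on the complement of $D^2\times S^2$.
\end{lem}

\begin{proof}
The trace of the surgery is $M\times[0,1]$ with a $2$-handle $D^2\times B^3$
attached. Extend the identity of $M$ over the handle by a null-homotopy of
$\partial P$ in $\Gamma_0$.

A spin structure on $\nu|_{\Gamma_0}$ gives one on $TM|_{\Gamma_0}$, and hence
one on $P$, whose normal bundle is framed by the base. Since $\partial P$ is
connected, the structure induced on it is the bounding one. The framing of $P$
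agrees with the product framing of $\partial P\times B^3$. So the structure
extends over the handle.
\end{proof}

Let $c$ be a negative cycle, and let $Q\subset P$ be a regular neighbourhood of
its chain. Choose a spin structure on $\nu|_{\Gamma_c}$. As in the last proof,
it determines a spin structure on $F$. We regard this as a quadratic form $q$
on $H_1(F;\Z/2)$, so that $q=1$ on the simple closed curves that inherit the
non-bounding structure.

A spin structure extends over a Lefschetz handle of either sign exactly when
$q=1$ on its vanishing cycle, because the framing of the handle differs from
that of the fibre by one. The thimbles of the chain lie in $\Gamma_c$, and
therefore $q(c_i)=1$ for all $i$.

Let $G$ be the group of mapping classes of $Q$, relative to the boundary, whose
extension by the identity to $F$ preserves $q$. It has finite index in
$\Mod(Q,\partial Q)$. It contains the Dehn twist $\tau_\gamma$ about every
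curve $\gamma\subset Q$ with $q(\gamma)=1$.

\begin{lem}\label{lem:28}
The element $\tau_c^{28}$ is a product of commutators in $G$.
\end{lem}

\begin{proof}
Let $d_1$ and $d_2$ be the boundary curves of a neighbourhood of
$c_1\cup\dots\cup c_5$. Each is homologous to $c_1+c_3+c_5$ modulo $2$, so
$q(d_i)=1$. Each meets $c_6$ once.

Twists about two curves that meet once are conjugate in the group that they
generate. So all the $\tau_{c_i}$ and $\tau_{d_i}$ have the same class $\tau$
in the abelianisation of $G$. The chain relation
\cite[Proposition 4.12]{FM}
$$(\tau_{c_1}\tau_{c_2}\tau_{c_3}\tau_{c_4}\tau_{c_5})^6=\tau_{d_1}\tau_{d_2}$$
gives $30\tau=2\tau$.
\end{proof}

\begin{lem}\label{lem:D}
Let $D\to B'$ be a Lefschetz fibration with fibre $F$ over a closed surface,
defined by a relation in $G$. Suppose that its vanishing cycles, if any, are
copies of $c$. Then $D$ has an $M$-structure that comes from $\Gamma_c$, agrees
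with that of $N_0$ on $F$ up to homotopy, and has a map that is constant on the
section $\{0\}\times B'\subset D^2\times B'$.
\end{lem}

\begin{proof}
The fibration is a product on $F-Q$, which contains the disc $D^2$. The map
$f:F\to\Gamma_c$ is trivial on $\pi_1(Q)$, so it is homotopic to a map that is
constant on $Q$. We define the map on $D$ as the resulting composite
$D\to F/Q\to\Gamma_c$.

Remove a small disc from $B'$. The spin structure $q$ extends over the part of
$D$ lying above the rest, because the monodromy preserves $q$ and $q(c)=1$.
On the boundary $F\times S^1$ the structure restricts to $q$ on $F$. It is
bounding on $\{0\}\times S^1$, since this circle bounds the section with its
product framing. Hence it extends over the remaining piece $F\times D^2$.
\end{proof}

\begin{prop}\label{prop:N}
There is a positive Lefschetz fibration $N\to B$, with non-separating vanishing
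cycles and with base of genus $h\ge2$, which has a section of square zero and
an $M$-structure with the following properties. We denote the section by $B$
too, and its exterior by $N^\circ$.
\begin{enumerate}
\item We have $[N]=[M]-j_0\kappa$ for some $j_0\ge2$, and $b^+(N)>1$.
\item The map $f$ is null-homotopic on $B$.
\item The map $f$ induces an isomorphism
$\pi_1(N^\circ)/\langle\!\langle\pi_1(\partial N^\circ)\rangle\!\rangle
\to\pi_1(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first remove the negative critical points of $N_0$. For each negative cycle
$c$, take a thin disc around its vanishing path, shortening the paths slightly
so that these discs are disjoint. Let $U_c\subset N_0$ be its preimage. It
retracts onto the union of $F$ and the thimble of $c$, so its structure comes
from $\Gamma_c$.

By Lemma~\ref{lem:28} there is a Lefschetz fibration $D_c$ as in
Lemma~\ref{lem:D} with $28$ positive critical points, all with vanishing cycle
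$c$. Reversing the orientation of the base identifies $U_c$ with a
neighbourhood of one singular fibre of $D_c$. We take this identification to be
the identity on $D^2\subset F$.

The two structures on $U_c$ both come from $\Gamma_c$ and agree on $F$. The map
$\pi_1(F)\to\pi_1(U_c)$ is onto and $\Gamma_c$ is aspherical. So the two maps to
$\Gamma_c$ are homotopic, and the two spin structures are isomorphic. We can
therefore apply Lemma~\ref{lem:reglue}. The effect is to replace the negative
critical point by $27$ positive ones with the same vanishing cycle, and to add
handles to the base. By Lemma~\ref{lem:graph} the bordism class changes by a
multiple of $\kappa$. Doing this for every $c$ gives a positive Lefschetz
fibration.

Next we raise the signature. Any one of the surfaces $Q$ contains a subsurface
of genus $g_0$ with one boundary component. Extend by the identity the
monodromy of the bundle fixed at the start of this section. This gives an
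$F$-bundle with the same signature, by Novikov additivity. Pull it back to a
finite cover of the base so that the monodromy lies in $G$, and orient the base
so that the signature is positive. Call the result $R$.

Lemma~\ref{lem:D} applies to $R$. By Lemmas~\ref{lem:graph}
and~\ref{lem:reglue}, a fibre sum with $R$ adds a negative multiple of $\kappa$
to the bordism class. It also raises the signature and the genus of the base.
After enough such sums we obtain $N$ with $h\ge2$, $j_0\ge2$ and
$\sigma(N)\ge2$. This proves (1).

All the gluings are the identity on $D^2\subset F$. So $N$ contains
$D^2\times B$, and the section is a connected sum of surfaces on each of which
$f$ is null-homotopic. This proves (2). The vanishing cycles are non-zero in
$H_1(P)=H_1(F)$, so they do not separate.

Finally, $N^\circ$ is a Lefschetz fibration with fibre $P$ and boundary
$\partial P\times B$. Its fundamental group is generated by $\pi_1(P)$ and
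$\pi_1(\partial N^\circ)$. Every vanishing cycle of $W_+$ and of $W_-$ is
null-homotopic in $N^\circ$. So by \eqref{eq:pi1} the inclusion of $P$ induces
a surjection from $\pi_1(M)$ onto the quotient in (3). By (2), the map $f$
induces a homomorphism from this quotient back to $\pi_1(M)$. The composite is
the identity, since $f|_P$ is homotopic to the inclusion. This proves (3).
\end{proof}

By \cite[Theorem 10.2.18]{GS}, $N$ has a symplectic form for which $B$ is
symplectic. It is minimal, because it is a relatively minimal Lefschetz
fibration over a surface of positive genus \cite{Stipsicz}.

\section{Gluing along the section}

We now build the manifolds that go on the other side of the neck $B\times S^1$.
They are all simply connected and are made from $K3$ surfaces.

\begin{defn}
A \emph{marking} of a symplectic $4$-manifold is a triple $(T,S,E)$ of embedded
surfaces. Here $T$ is a symplectic torus of square zero, and $S$ is a
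symplectic sphere of square $-2$ meeting $T$ once, transversely and positively.
The surface $E$ is a sphere that meets $S$ once transversely and misses $T$.
\end{defn}

The next lemma is a form of the three nuclei of Gompf and Mrowka \cite{GM}.

\begin{lem}\label{lem:K3}
The $K3$ surface has a symplectic form with three disjoint markings.
\end{lem}

\begin{proof}
Give $\R^4/\Z^4$ the symplectic form
$\sum(dx_a\wedge dx_b+dx_c\wedge dx_4)$, summed over the cyclic permutations
$(a,b,c)$ of $(1,2,3)$. Consider the symplectic tori
$T_c=\{x_c=\frac14,\ x_4=\frac c{10}\}$ for $c=1,2,3$, and
$$S_1=\{x_2=x_3=\tfrac12\},\quad S_2=\{x_1=\tfrac12,\ x_3=0\},\quad
S_3=\{x_1=x_2=0\}.$$
The only intersections among the nine tori $T_c$, $-T_c$, $S_c$ are one
positive point of $S_c$ with each of $T_c$ and $-T_c$. Each $S_c$ contains four
fixed points of $x\mapsto-x$.

Divide by this involution. Resolve the sixteen singular points by small
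symplectic blow-ups, using linear symplectic coordinates in which $S_c$, when
present, is a complex line. We get the Kummer surface. The image of $T_c$, the
proper transform of $S_c$, and an exceptional sphere meeting the latter form a
marking. These three markings are disjoint.
\end{proof}

Let $Y$ be a simply connected spin symplectic manifold with $b^+>1$ and with a
marking $(T,S,E)$. The sphere $S$ shows that $Y-T$ is simply connected. For
$h\ge1$, let $Y(h)$ be the result of knot surgery on $T$ with the torus knot of
type $(2,2h-1)$, which is fibred of genus $h-1$. Markings disjoint from the
given one survive in $Y(h)$.

\begin{lem}\label{lem:Yh}
The manifold $Y(h)$ contains a symplectic surface $\Sigma$ of genus $h$ and
square zero with simply connected complement. If $L$ is a basic class of $Y$
and $|v|\le h-1$, then $SW_{Y(h)}(L+2vT)=\pm SW_Y(L)$.
\end{lem}

\begin{proof}
In the knot surgery, $S$ is joined to a fibre surface of the knot. It becomes a
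symplectic surface of genus $h-1$ and square $-2$ \cite{Gompf}, \cite{FS}. Let
$\Sigma$ be obtained by smoothing its union with a parallel copy of $T$. The
sphere $E$ meets $\Sigma$ once, so the complement is simply connected.

In $Y$ both $T$ and $S+T$ are represented by tori of square zero. By (b),
every basic class of $Y$ has $L\cdot S=0$. So the classes $L+2vT$ are distinct
for distinct pairs $(L,v)$. Now apply (c), noting that all $2h-1$ coefficients
of the Alexander polynomial are $\pm1$.
\end{proof}

Given two such marked manifolds, put $Y*_mY'=Y(m)\#_\Sigma Y'(m)$, glued so as
to be spin (Remark~\ref{rem:framing}). It is simply connected and symplectic.
Its signature is $\sigma(Y)+\sigma(Y')$ and its Euler characteristic is
$\chi(Y)+\chi(Y')+4(m-1)$. One marking of each summand has been used up.

For $j\ge2$ and $m\ge1$, let $Y_{j,m}$ be obtained from $K3*_mK3$ by adding
$j-2$ further copies of $K3$ with the operation $*_1$. Then
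$$\sigma(Y_{j,m})=-16j,\qquad\chi(Y_{j,m})=24j+4(m-1),$$
and $j+2$ disjoint markings remain. Choose two of them, $(T_*,S_*,E_*)$ and
$(T,S,E)$.

Let $h$ be the genus of the section $B$ of Proposition~\ref{prop:N}. For
$n\ge0$ define
$$Z_{j,m,n}=\bigl(Y_{j,m}(n+1)\bigr)(h),$$
using the marking with $T_*$ first and the marking with $T$ second. Let
$\Sigma$ be the surface of genus $h$ provided by the second step, and let
$V_{j,m,n}$ be its exterior. This is simply connected and spin. Its signature
and Euler characteristic do not depend on $n$.

By Proposition~\ref{prop:N}(2), a null-homotopy of $f$ on $D^2\times B$ turns
the $M$-structure there into a spin structure. Fix it. For $i\ge0$ set
$$X_{i,m,n}=N\#_{B=\Sigma}Z_{j_0+i,m,n}=N^\circ\cup V_{j_0+i,m,n},$$
where the gluing matches the spin structures as in Remark~\ref{rem:framing}.

These manifolds are symplectic. They are minimal by Usher's theorem
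\cite{Usher}, since $N$ is minimal, the other summand is spin, and neither is a
sphere bundle.

\begin{prop}\label{prop:homeo}
There are integers $r$ and $s$ such that, for all $i,n\ge0$ and all $m$ with
$2m-2\ge r$,
$$X_{i,m,n}\approx M\#iK3\#(s-r+i+2m-2)\HH.$$
\end{prop}

\begin{proof}
Put $X=X_{0,1,0}$, and give $Z_{j_0,1,0}$ the $M$-structure with constant map.
By Lemma~\ref{lem:reglue}, $X$ has an $M$-structure of class
$[M]-j_0\kappa+j_0\kappa=[M]$. As $V_{j_0,1,0}$ is simply connected,
Proposition~\ref{prop:N}(3) shows that $f:X\to M$ is an isomorphism on $\pi_1$.
Proposition~\ref{prop:kreck} gives $r$ and $s$ with
$X\#r\HH\cong M\#s\HH$.

The two manifolds
$$V_{j_0+i,m,n}\qquad\text{and}\qquad V_{j_0,1,0}\#iK3\#(i+2m-2)\HH$$
have the same signature. Each has Euler characteristic
$\chi(V_{j_0,1,0})+24i+4(m-1)$. Both are indefinite, as they contain the
surfaces $T$ and $S$ of an unused marking. They induce the same spin structure
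on $\partial N^\circ$. By Proposition~\ref{prop:boyer} they are homeomorphic
relative to the boundary. Extending by the identity of $N^\circ$ gives
$$X_{i,m,n}\approx X\#iK3\#(i+2m-2)\HH.$$
When $2m-2\ge r$, we can replace $X\#r\HH$ by $M\#s\HH$ on the right.
\end{proof}

Note that topological surgery has been applied only to simply connected pieces.
This is why the group $\pi_1(M)$ imposes no restriction.

\begin{prop}\label{prop:count}
We have $\beta(X_{i,m,n})\ge2n+1$.
\end{prop}

\begin{proof}
Write $X=X_{i,m,n}$, $Z=Z_{j_0+i,m,n}$ and $Y=Y_{j_0+i,m}$. By (c),
$$K_Z=K_Y+2nT_*+2(h-1)T.$$
Fact (a) and two applications of Lemma~\ref{lem:Yh} give
$$SW_Z(K_Z-2uT_*)=\pm1\qquad(0\le u\le2n).$$

A parallel copy of $T_*$ is a symplectic torus of square zero in the exterior
of $\Sigma$. So $K_X\cdot T_*=K_Z\cdot T_*=0$, and the characteristic classes
$k_u=K_X-2uT_*$ satisfy
$$k_u^2=K_X^2=K_N^2+K_Z^2+8(h-1).$$
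On the two sides of the neck, $k_u$ restricts to $K_N$ and to $K_Z-2uT_*$. On
the neck it is the pull-back of the canonical class of $\Sigma$.

Apply Proposition~\ref{prop:product} to $k_u$. The classes on the right-hand
side have the form $\ell_1=K_N+aB$ and $\ell_2=K_Z-2uT_*+b\Sigma$. Their squares
are $K_N^2+4a(h-1)$ and $K_Z^2+4b(h-1)$, so $a+b=0$. If both are basic, the
inequality $k^2\ge2\chi+3\sigma$ gives $a\ge0$ and $b\ge0$. Only the term with
$a=b=0$ survives, and the right-hand side is $\pm1$.

Hence $X$ has a basic class that agrees with $k_u$ on the exterior of $\Sigma$
in $Z$. This exterior contains the closed surface obtained from $S_*$ by the
knot surgery, which meets $T_*$ once. So different values of $u$ give different
basic classes.
\end{proof}

Theorem~\ref{thm:1} is a consequence of the following, with $i=0$. Indeed a
topological manifold with vanishing Kirby-Siebenmann invariant is smoothable
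after adding copies of $S^2\times S^2$ \cite[Section 8.6]{FQ}, and this only
shifts $k_0$.

\begin{thm}\label{thm:general}
Let $M$ be a closed oriented smooth $4$-manifold. There is a number $k_0$ with
the following property. If $i\ge0$, $k\ge k_0+i$, and
$M\#iK3\#k\HH$ has $b^+-b_1$ odd, then this manifold is homeomorphic to minimal
symplectic manifolds with arbitrarily many basic classes.
\end{thm}

\begin{proof}
Take $k_0=s$. As $m$ varies subject to $2m-2\ge r$, the number
$k=s-r+i+2m-2$ takes all the values $k\ge s+i$ of one parity. It is the parity
for which $b^+-b_1$ is odd, because $X_{i,m,n}$ is almost complex. Now let $n$
vary, and use Propositions~\ref{prop:homeo} and~\ref{prop:count}.
\end{proof}

\section{Finite groups and even $b^+$}

In this section we deduce the other results of Section 1. For finite groups we
use the cancellation theorem of Hambleton and Kreck \cite[Theorem B]{HK93}.
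It says that two closed oriented topological $4$-manifolds with finite
fundamental group are homeomorphic, provided that they become so after adding
the same number of copies of $S^2\times S^2$, and that one of them has an
$S^2\times S^2$ summand.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
A finite group $\pi$ has finitely many oriented normal $1$-types. The
four-dimensional bordism group of each is finite modulo the class of $K3$.
This follows from the spectral sequence with
$E^2_{p,q}=H_p(\pi;\Omega_q^{\Spin})$, or $H_p(\pi;\Omega_q^{SO})$ when the
universal cover is not spin \cite{Teichner}.

From each coset that is represented by a manifold with $\sigma\le0$, choose
such a manifold of largest signature. By Kreck's theorem we get a finite list
of smooth manifolds $M_a$ with the following property. Every smooth manifold
with group $\pi$ and $\sigma\le0$ is stably diffeomorphic to some $M_a\#iK3$
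with $i\ge0$.

Let $M$ be as in the statement. It is stably smoothable, so it is stably
homeomorphic to some $M_a\#iK3$. Define $k$ by
$\chi(M)=\chi(M_a)+22i+2k$. Then
$$(2\chi+3\sigma)(M)=(2\chi+3\sigma)(M_a)+4(k-i).$$
Choose $C(\pi)$ so large that $k-i$ is forced to be positive and at least the
constant of Theorem~\ref{thm:general} for every $M_a$. Cancellation gives
$M\approx M_a\#iK3\#k\HH$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}]
For (1), put $b=b^+(M)+k$. If $b$ is odd we use Theorem~\ref{thm:1}. Otherwise
put $t=1$ if $b\equiv2\pmod4$, and $t=3$ if $b\equiv4\pmod8$. For large $k$,
Theorem~\ref{thm:1} applied to $M\#t\Kb$ gives a symplectic manifold
$$X\approx M\#t\Kb\#(k-22t)\HH,\qquad b^+(X)=b-3t\equiv3\pmod4.$$
We have $K3\#\Kb\approx22\HH$ by Freedman's theorem. Hence
$$X\#K3(n+1)\#(t-1)K3\approx M\#k\HH$$
for all $n\ge0$. By Lemma~\ref{lem:Yh}, $K3(n+1)$ has $2n+1$ classes of square
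zero with invariant $\pm1$. Use the canonical $\Spin^{\C}$ structures on the
other summands. Proposition~\ref{prop:bauer} then gives $\beta'\ge2n+1$, so
there are infinitely many diffeomorphism types. This way of counting is
that of \cite{IL}.

For (2), orient $M$ so that $\sigma\le0$, and thus $b^+=\min(b^+,b^-)$. The
relevant bordism group is $\Z\oplus H_4(\pi_1(M))$, where the first summand
records the signature and the second is finite. So $M$ is stably homeomorphic
to $M_a\#|\sigma|\CPb$, with $M_a$ in a finite list of smooth manifolds of
signature zero. When $b^+(M)$ is large, cancellation gives
$$M\approx M_a\#k\HH\#|\sigma|\CPb,\qquad k=b^+(M)-b^+(M_a).$$
By the proof of (1), $M_a\#k\HH$ has smooth structures on which $\beta$ or
$\beta'$ is unbounded. This remains true after blowing up.
\end{proof}

\begin{rem}
When $\pi_1(M)$ is residually finite, the symplectic manifolds of
Theorems~\ref{thm:1} and~\ref{thm:2} are irreducible \cite{HamK}. For example,
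let $M$ be $T^4$, a product of surfaces, a closed oriented hyperbolic
$4$-manifold, or a connected sum of such manifolds. Then $M\#k\HH$ has
infinitely many irreducible smooth structures for all large $k$ of the right
parity.
\end{rem}

\begin{rem}
We give no numerical values for $k_0$ or $C(\pi)$, and for the cyclic groups
that they treat, \cite{BSS} and \cite{LT} have explicit bounds that we do not
recover. We make no claim about an unstabilised $M$ with small $b^+$, or about
non-orientable manifolds. The case of even $b^+-b_1$ is covered only to the
extent stated in Corollary~\ref{cor:3}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bauer} S. Bauer, A stable cohomotopy refinement of Seiberg-Witten
invariants: II, Invent. Math. 155 (2004), 21--40.

\bibitem{Baykur} R. \.I. Baykur, K\"ahler decomposition of 4-manifolds,
Algebr. Geom. Topol. 6 (2006), 1239--1265.

\bibitem{BH} R. \.I. Baykur and N. Hamada, Exotic 4-manifolds with signature
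zero, arXiv preprint, 2023.

\bibitem{BSS} R. \.I. Baykur, A. Stipsicz and Z. Szab\'o, Smooth structures on
four-manifolds with finite cyclic fundamental groups, arXiv:2406.09007.

\bibitem{Boyer} S. Boyer, Simply-connected 4-manifolds with a given boundary,
Trans. Amer. Math. Soc. 298 (1986), 331--357.

\bibitem{EKKOS} H. Endo, M. Korkmaz, D. Kotschick, B. Ozbagci and A. Stipsicz,
Commutators, Lefschetz fibrations and the signatures of surface bundles,
Topology 41 (2002), 961--977.

\bibitem{EF} J. Etnyre and T. Fuller, Realizing 4-manifolds as achiral
Lefschetz fibrations, Int. Math. Res. Not. (2006).

\bibitem{FM} B. Farb and D. Margalit, A primer on mapping class groups,
Princeton University Press, 2012.

\bibitem{FP} J. Fine and D. Panov, Symplectic domination, Bull. London Math.
Soc. 53 (2021), 100--103.

\bibitem{FS} R. Fintushel and R. Stern, Knots, links, and 4-manifolds, Invent.
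Math. 134 (1998), 363--400.

\bibitem{FS6} R. Fintushel and R. Stern, Six lectures on four 4-manifolds, in
Low dimensional topology, IAS/Park City Math. Ser. 15, 2009.

\bibitem{FQ} M. Freedman and F. Quinn, Topology of 4-manifolds, Princeton
University Press, 1990.

\bibitem{Gompf} R. Gompf, A new construction of symplectic manifolds, Ann. of
Math. 142 (1995), 527--595.

\bibitem{GM} R. Gompf and T. Mrowka, Irreducible 4-manifolds need not be
complex, Ann. of Math. 138 (1993), 61--111.

\bibitem{GS} R. Gompf and A. Stipsicz, 4-manifolds and Kirby calculus, Amer.
Math. Soc., 1999.

\bibitem{HK90} I. Hambleton and M. Kreck, Smooth structures on algebraic
surfaces with finite fundamental group, Invent. Math. 102 (1990), 109--114.

\bibitem{HK93} I. Hambleton and M. Kreck, Cancellation of hyperbolic forms and
topological four-manifolds, J. Reine Angew. Math. 443 (1993), 21--47.

\bibitem{HamK} M. Hamilton and D. Kotschick, Minimality and irreducibility of
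symplectic four-manifolds, Int. Math. Res. Not. (2006).

\bibitem{Harer} J. Harer, Stability of the homology of the mapping class groups
of orientable surfaces, Ann. of Math. 121 (1985), 215--249.

\bibitem{IL} M. Ishida and C. LeBrun, Spin manifolds, Einstein metrics, and
differential topology, Math. Res. Lett. 9 (2002), 229--240.

\bibitem{Kreck} M. Kreck, Surgery and duality, Ann. of Math. 149 (1999),
707--754.

\bibitem{LT} R. Ladu and S. Tagliente, On smooth structures over 4-manifolds
with fundamental group of even order, arXiv:2603.29794.

\bibitem{Meyer} W. Meyer, Die Signatur von Fl\"achenb\"undeln, Math. Ann. 201
(1973), 239--264.

\bibitem{MST} J. Morgan, Z. Szab\'o and C. Taubes, A product formula for the
Seiberg-Witten invariants and the generalized Thom conjecture, J. Differential
Geom. 44 (1996), 706--788.

\bibitem{Munoz} V. Mu\~noz, Constraints for Seiberg-Witten basic classes of
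glued manifolds, arXiv preprint, November 1995.

\bibitem{Park} J. Park, The geography of symplectic 4-manifolds with an
arbitrary fundamental group, Proc. Amer. Math. Soc. 135 (2007), 2301--2307.

\bibitem{Stipsicz} A. Stipsicz, Chern numbers of certain Lefschetz fibrations,
Proc. Amer. Math. Soc. 128 (2000), 1845--1851.

\bibitem{Taubes} C. Taubes, The Seiberg-Witten invariants and symplectic forms,
Math. Res. Lett. 1 (1994), 809--822; More constraints on symplectic forms from
Seiberg-Witten invariants, ibid. 2 (1995), 9--13.

\bibitem{TaubesGr} C. Taubes, $SW\Rightarrow Gr$: from the Seiberg-Witten
equations to pseudo-holomorphic curves, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem{Teichner} P. Teichner, On the signature of four-manifolds with
universal covering spin, Math. Ann. 295 (1993), 745--759.

\bibitem{Torres} R. Torres, Some constructions of nonorientable 4-manifolds,
arXiv:2607.15062.

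\bibitem{Usher} M. Usher, Minimality and symplectic sums, Int. Math. Res. Not.
(2006).

\bibitem{Wall} C. T. C. Wall, Surgery on compact manifolds, second edition,
Amer. Math. Soc., 1999.

\bibitem{Witten} E. Witten, Monopoles and four-manifolds, Math. Res. Lett. 1
(1994), 769--796.

\end{thebibliography}

\end{document}
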